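# The exact error of regularized estimates in high-dimensional time series models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Error bounds for the lasso in Gaussian time series charge for dependence through the extreme values of the spectral density. We determine the error itself, together with the distribution of the estimate, when the number of predictors is proportional to the sample size. The estimate is close to the solution of a penalized Gaussian denoising problem whose parameters are explicit integrals of the spectral density against two self-consistent functions of frequency. The result covers stochastic regression with serially correlated errors and stable vector autoregressions (VAR), where it reveals a bias of order one that is unrelated to shrinkage. It follows from a general theorem that gives the exact asymptotics of strongly convex–concave problems driven by a Gaussian matrix with *arbitrary* correlations, assuming only that its covariance is bounded in operator norm.

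## 1. Introduction

Penalized regressions and vector autoregressions are routinely fitted in macroeconomics, genomics and neuroscience, where the number of series is often comparable to the number of time points. Their theory consists largely of upper bounds. Basu and Michailidis (2015) proved that, for stable Gaussian processes, the lasso attains the rate known for independent data, multiplied by a factor built from the extreme eigenvalues of the spectral density. Their simulations show a subtler effect: error curves for different processes are far apart at moderate sample sizes and merge at large ones. They argued that an integrated spectrum should eventually replace the spectral peak, and left the exact rate open.

For independent observations, the error of the lasso is known exactly when $p$ and $n$ are proportional [Bayati and Montanari (2012), Miolane and Montanari (2021), Celentano, Montanari and Wei (2023)]. The proofs use approximate message passing or the convex Gaussian min–max theorem [Thrampoulidis, Oymak and Hassibi (2015)], and both rely on a product structure in the design. A multivariate time series generally has none. Its cross-sectional dependence varies with frequency, and in an autoregression the errors feed back into later predictors.

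We show that no product structure is needed. A bounded spectral density, the stability condition of Basu and Michailidis, is enough for an exact theory of strongly convex penalties. A mild nondegeneracy condition extends the theory to the lasso. We apply it to two models.

**Stochastic regression.** Let

$$
y^t=\langle\beta^*,X^t\rangle+\varepsilon^t,\qquad 
\hat\beta\in\operatorname*{argmin}_{\beta\in\mathbb R^p}\ \frac1{2n}|y-\mathcal X\beta|^2+\operatorname{pen}(\beta), \tag{1.1}
$$

where $\mathcal X$ has rows $X^1,\dots,X^n$. We find that $\hat\beta$ behaves like a population estimate, perturbed by Gaussian noise, for a process whose spectrum has been multiplied by a weight $\omega(\theta)$. The weight is small where the selected predictors have much power. It approaches one as the fitted model becomes small relative to $n$, and the integrated spectrum then emerges.

**Vector autoregression.** Each equation of a VAR($d$) model has the form (1.1), with errors correlated with future predictors. A nonconstant weight $\omega$ mixes past and future, so the estimate is centered at a vector $\beta^\dagger$ that can differ from $\beta^*$. We compute $\beta^\dagger$.

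**Outline of the paper.** Section 2 contains the general theorem, its version for the lasso and its spectral form. Sections 3 and 4 treat the two models and compare the results with earlier work. Section 5 describes other estimates covered by the theory, and Section 6 discusses its limits. The argument specific to the lasso is in the Appendix.

**Notation.** We write $|\cdot|$ for the Euclidean norm and $\|x\|_{L^2}=(\mathbb E|x|^2)^{1/2}$. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ are the operator, Frobenius and trace norms. The distance $W_1(x,x')$ is the minimum of $\mathbb E|x-x'|$ over couplings. For a stationary process, $\Gamma_Y(\ell)=\operatorname{Cov}(Y^t,Y^{t+\ell})$, and $F_Y(\theta)=\sum_\ell\Gamma_Y(\ell)e^{-i\ell\theta}$ is $2\pi$ times the spectral density. Throughout, $K\ge1$ is fixed, and $C,c>0$ are constants that depend only on $K$.

## 2. Exact asymptotics for dependent Gaussian designs

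### 2.1. State equations

Let $Z$ be a centered Gaussian $n\times m$ matrix.

**Assumption 2.1.** $m\le Kn$ and $\|\operatorname{Cov}(\operatorname{vec}Z)\|\le K/n$.

If the rows of $\sqrt nZ$ are consecutive observations of a stationary process, the second condition holds whenever $\|F(\theta)\|\le K$ almost everywhere [Basu and Michailidis (2015), Proposition 2.3].

Let $a$ and $b$ be closed proper convex functions, with $b$ even. We study the saddle point $(\hat w,\hat u)$ of

$$
\min_{w\in\mathbb R^m}\max_{u\in\mathbb R^n}\ \{u'Zw+a(w)-b(u)+h_w'w+h_u'u\}. \tag{2.1}
$$

Here $h=(h_w,h_u)$ is centered Gaussian, $h_w,h_u,Z$ are independent, and $\|\operatorname{Cov}h\|\le K/n$. A nonzero $h$ is needed only in the Appendix. Problem (1.1) is the case $h=0$, $b(u)=|u|^2/2$ and

$$
Z=n^{-1/2}[\,\varepsilon:\mathcal X\,],\qquad w=(w_0,\beta^*-\beta),\qquad 
a(w)=\begin{cases}\operatorname{pen}(\beta),&w_0=1,\\ \infty,&w_0\ne1.\end{cases} \tag{2.2}
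$$

It is convenient to compute the limit from a second centered Gaussian matrix $\tilde Z$ satisfying Assumption 2.1. The choice $\tilde Z=Z$ is always allowed. Put $z=(w,u)$, $\psi(z)=a(w)-b(u)$ and

$$
G=\begin{pmatrix}0&Z'\\ Z&0\end{pmatrix},\qquad \mathcal S_0(M)=\mathbb E[GMG],\qquad \mathcal S(M)=\mathbb E[\tilde GM\tilde G],
$$

where $\tilde G$ is built from $\tilde Z$ in the same way. The discrepancy between the two matrices is

$$
\Delta=\sup\big\{\|(\mathcal S-\mathcal S_0)(\operatorname{diag}(M_w,M_u))\|_*:\ M_w\succeq0,\ \operatorname{tr}M_w\le1,\ 0\preceq M_u\preceq I/n\big\}.
$$

**Definition 2.2.** Let $Q=\operatorname{diag}(Q_w,Q_u)$ and $\chi=\operatorname{diag}(-\chi_w,\chi_u)$, where all four blocks $Q_w,Q_u,\chi_w,\chi_u$ are positive semidefinite. Let $\xi=(\zeta,\eta)\sim N(0,\mathcal S(Q))$ be independent of $h$, and let $z^\circ=(w^\circ,u^\circ)$ be the saddle point of
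$$\psi(z)+(h+\xi)'z+\tfrac12z'\mathcal S(\chi)z .$$
The *state equations* are

$$
\mathbb E\,z^\circ z^{\circ\prime}=Q,\qquad \mathbb E\,z^\circ\xi'=\chi\,\mathcal S(Q). \tag{2.3}
$$

When $\mathcal S(Q)$ is nonsingular, Stein's lemma turns the second equation into $\chi=\mathbb E[\partial z^\circ/\partial\xi]$. Write $\mathcal S(Q)=\operatorname{diag}(V,U)$ and $\mathcal S(\chi)=\operatorname{diag}(R,-T)$. Then

$$
w^\circ=\operatorname*{argmin}_w\ \{a(w)+(h_w+\zeta)'w+\tfrac12w'Rw\},\qquad \zeta\sim N(0,V),
$$

a problem that contains no random matrix. We also follow the subgradients

$$
\hat q=-(Z'\hat u+h_w)\in\partial a(\hat w),\qquad q^\circ=-(\zeta+Rw^\circ+h_w)\in\partial a(w^\circ).
$$

### 2.2. Approximation theorems

**Theorem 2.3 (Arbitrary Gaussian dependence).** *Let $Z$ and $\tilde Z$ satisfy Assumption 2.1. Let $a$ and $b$ be $\mu$-strongly convex, $0<\mu\le1$, with $|\operatorname{argmin}a|\le K$. Then the state equations have a solution, and the law of $(z^\circ,q^\circ)$ is the same for all solutions. With $r_n=n^{-1/2}+\Delta$,*

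$$
W_1(\hat w,w^\circ)\le C\mu^{-C}r_n^{1/2},\qquad 
W_1\big((\hat w,\hat q),(w^\circ,q^\circ)\big)\le C\mu^{-C}r_n^{1/6}.
$$

*If $b(u)=|u|^2/2$, there is a solution with $\chi_u=(I+T)^{-1}$.*

The lasso penalty is not strongly convex, so the design must supply some curvature.

**Assumption 2.4.** For every $w$ and every orthogonal projection $P$ of $\mathbb R^n$,
$$\mathbb E|PZw|^2\ge K^{-1}(\operatorname{rank}P/n)^K|w|^2 .$$

**Theorem 2.5 (Lasso).** *Let $Z,\tilde Z$ satisfy Assumption 2.1, let $Z$ satisfy Assumption 2.4, and let $\Delta\le Kn^{-1/2}$. Take $h=0$, $b(u)=|u|^2/2$ and $a$ as in (2.2), with*
$$\operatorname{pen}(\beta)=\lambda\|\beta\|_1/\sqrt n,\qquad K^{-1}\le\lambda\le K,\qquad|\beta^*|\le K.$$
*For $n\ge C$, the state equations have a solution with $\chi_u=(I+T)^{-1}$. Every such solution satisfies*

$$
cI\preceq R\preceq CI,\qquad cI\preceq nV\preceq CI,\qquad \operatorname{tr}\chi_u=n-\mathbb E\|\beta^\circ\|_0 ,
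$$

*where $w^\circ=(1,\beta^*-\beta^\circ)$. Moreover, $Z$ and $\zeta$ can be coupled so that, with probability at least $1-Cn^{-c}$, every lasso solution satisfies*
$$|\hat w-w^\circ|+|\hat q-q^\circ|\le Cn^{-c}.$$

No sparsity of $\beta^*$ is required, and $p$ may exceed $n$.

### 2.3. Spectral form

Now let $Y^t=(\varepsilon^t,X^t)\in\mathbb R^{1+p}$ be a centered stationary Gaussian process. Its two components may be dependent. Write $F=F_Y$, with blocks $F_\varepsilon$, $F_{X\varepsilon}$ and $F_X$.

**Assumption 2.6.**

(a) $\sum_\ell(1+|\ell|^{1/2})\|\Gamma_Y(\ell)\|\le K$.

(b) For all unit $w\in\mathbb R^{1+p}$ and all $x>0$, the set $\{\theta\in[-\pi,\pi]:w'F(\theta)w<x\}$ has measure at most $Kx^{1/K}$.

Let $\operatorname{av}[\cdot]$ denote the average over the Fourier frequencies $2\pi l/n$. The unknowns are two even scalar functions on these frequencies: a weight $\omega>0$ and a residual spectrum $F^\circ\ge0$. They determine

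$$
R_X=\operatorname{av}[\omega F_X],\qquad V_X=\frac1n\operatorname{av}[\omega^2F^\circ F_X],\qquad 
\beta^\dagger=\beta^*+R_X^{-1}\operatorname{av}[\omega F_{X\varepsilon}], \tag{2.4}
$$

$$
\beta^\circ=\operatorname*{argmin}_\beta\Big\{\tfrac12(\beta-\beta^\dagger)'R_X(\beta-\beta^\dagger)-\zeta_X'\beta+\operatorname{pen}(\beta)\Big\},\qquad \zeta_X\sim N(0,V_X), \tag{2.5}
$$

where $R_X$ and $V_X$ are required to be nonsingular. With $w^\circ=(1,\beta^*-\beta^\circ)$, the system is closed by

$$
\frac1{\omega(\theta)}=1+\frac1n\operatorname{tr}\Big(F_X(\theta)\,\mathbb E\frac{\partial\beta^\circ}{\partial\zeta_X}\Big),\qquad 
F^\circ(\theta)=\mathbb E\big[w^{\circ\prime}F(\theta)w^\circ\big]. \tag{2.6}
$$

**Theorem 2.7 (Exact error for time series).** *Let Assumption 2.6 hold, with $p\le Kn$, $|\beta^*|\le K$ and $n\ge C$. Let the penalty be either $\lambda\|\beta\|_1/\sqrt n$ with $K^{-1}\le\lambda\le K$, or a closed proper $K^{-1}$-strongly convex function whose minimizer has norm at most $K$.*

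*Then (2.4)–(2.6) have a solution. For every solution, the data can be coupled with $\zeta_X$ so that, with probability at least $1-Cn^{-c}$,*

$$
|\hat\beta-\beta^\circ|\le Cn^{-c},\qquad 
\Big|\,|\hat\beta-\beta^*|-\|\beta^\circ-\beta^*\|_{L^2}\Big|\le Cn^{-c},
$$

$$
\Big|\hat\beta+\tfrac1nR_X^{-1}\mathcal X'(y-\mathcal X\hat\beta)-\beta^\dagger-R_X^{-1}\zeta_X\Big|\le Cn^{-c}. \tag{2.7}
$$

*For the lasso, $\operatorname{av}[\omega]=1-\kappa$, where $\kappa=\mathbb E\|\beta^\circ\|_0/n$.*

Assumption 2.6(a) is used, beyond bounding $F$, only to replace Toeplitz matrices by circulants. For a spectral density that is merely bounded, Theorems 2.3 and 2.5 apply with $\tilde Z=Z$.

We now prove Theorems 2.3 and 2.7. The first proof interpolates between the random matrix and its limit. This idea comes from Bandeira, Boedihardjo and van Handel (2023), who used it for spectra. Keeping the parameters self-consistent along the path is in the spirit of Barbier and Macris (2019). Convexity has been used to solve scalar state equations, for instance by Bellec and Koriyama (2023). The splitting of a matrix–vector product in Step 2 has an i.i.d. analogue in Jones and Pesenti (2024).

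**Proof of Theorem 2.3.** Let $B$ denote any bound of the form $C\mu^{-C}$, and let $D=\operatorname{diag}(I_m,-I_n)$, so that $DG=-GD$. The covariances of $\operatorname{vec}G$ and $\operatorname{vec}\tilde G$ have norm at most $v^2=2K/n$. Both $\mathcal S$ and $\mathcal S_0$ therefore satisfy

$$
\begin{gathered}
\operatorname{tr}(M_1\mathcal S(M_2))=\operatorname{tr}(\mathcal S(M_1)M_2),\qquad \mathcal S(DM)=-D\mathcal S(M),\\ 
0\preceq\mathcal S(M)\preceq v^2(\operatorname{tr}M)I\quad\text{for }M\succeq0 .
\end{gathered} \tag{2.8}
$$

In particular, $\operatorname{tr}\mathcal S(M)\le C\operatorname{tr}M$ for $M\succeq0$, and $\|\mathcal S(M)\|\le C\|M\|$ for symmetric $M$. A net argument gives $\mathbb P(\|G\|>x)\le e^{-cnx^2}$ for $x\ge C$.

Put $\partial\psi(z)=\partial a(w)\times(-\partial b(u))$. Strong convexity gives

$$
\langle D(z^1-z^2),q^1-q^2\rangle\ge\mu|z^1-z^2|^2\qquad\text{whenever }q^i\in\partial\psi(z^i). \tag{2.9}
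$$

*Step 1: an interpolating family.* Fix $(s,t)\in[0,1]^2$. Take $(Q,\chi)$ of the form in Definition 2.2, and let $\xi\sim N(0,\mathcal S(Q))$ be independent of $(G,h)$. Define $z$ by

$$
q:=-(h+sGz+te)\in\partial\psi(z),\qquad e:=\xi+t\,\mathcal S(\chi)z. \tag{2.10}
$$

Since $DG$ is antisymmetric and $D\mathcal S(\chi)\succeq0$, multiplication by $D$ makes this a maximal strongly monotone inclusion. It has a unique solution, which is $\mu^{-1}$-Lipschitz in $h+t\xi$. If $z_*$ is the saddle point of $\psi$, then

$$
\mu|z-z_*|\le|h+sGz_*+t\xi+t^2\mathcal S(\chi)z_*|. \tag{2.11}
$$

Replacing $(G,h,\xi)$ by $(-G,Dh,D\xi)$ preserves the joint law and, because $b$ is even, replaces $z$ by $Dz$. Hence $\mathbb Eu=0$ and $\mathbb Ezz'$ is block diagonal.

Call $z$ an *$(s,t)$-solution* if
$$\mathbb Ezz'=Q,\qquad \mathbb Ez\xi'=t\chi\mathcal S(Q).$$
The point $(1,0)$ gives problem (2.1), and the point $(0,1)$ gives the state equations.

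*Step 2: the vector $e$ obeys the same identities as $Gz$.* Let $z$ be an $(s,t)$-solution, and let $x$ be a square integrable random vector on the same space. Adjoin a vector $\xi^x$ such that $(\xi,\xi^x)$ is centered Gaussian, is independent of $(G,h)$, and has the covariance of $(\tilde Gz,\tilde Gx)$ for an independent $\tilde G$.

The conditional mean of $\xi^x$ given $(G,h,\xi)$ is its linear regression on $\xi$. Thus $\mathbb Ez\xi^{x\prime}=t\chi\mathcal S(\mathbb Ezx')$. Taking traces and using (2.8),

$$
\mathbb E\langle x,e-\xi\rangle=\mathbb E\langle z,\xi^x\rangle,\qquad 
\mathbb E\langle Dx,e-\xi\rangle=-\mathbb E\langle Dz,\xi^x\rangle. \tag{2.12}
$$

The choice $x=e-\xi$ gives $\|e\|_{L^2}\le C\|z\|_{L^2}$.

Now take two solutions $z^1,z^2$, possibly for different $(s,t,\psi)$, built on the same $(G,h)$. The cross-covariances of jointly Gaussian $\xi^1,\xi^2$ with the prescribed marginals form a compact convex set. Each determines a joint law of $(z^1,z^2)$. The map sending it to $\mathcal S(\mathbb Ez^1z^{2\prime})$ is continuous. It takes values in the same set, because this matrix is the cross-covariance of $\tilde Gz^1$ and $\tilde Gz^2$. By Brouwer's theorem, there is a coupling with

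$$
\mathbb E\xi^1\xi^{2\prime}=\mathcal S(\mathbb Ez^1z^{2\prime}).
$$

We always use this coupling. Under it, $\xi^i$ can serve as $\xi^x$ for $x=z^i$, so (2.12) gives

$$
\mathbb E\langle z^i,e^j\rangle=\mathbb E\langle z^j,e^i\rangle,\qquad 
\mathbb E\langle Dz^i,e^j\rangle=-\mathbb E\langle Dz^j,e^i\rangle,\qquad i,j\in\{1,2\}. \tag{2.13}
$$

Write $\delta=z^1-z^2$. We also have

$$
\|e^1-e^2\|_{L^2}\le C\|\delta\|_{L^2}. \tag{2.14}
$$

Indeed, $\|\xi^1-\xi^2\|_{L^2}^2=\operatorname{tr}\mathcal S(\mathbb E\delta\delta')\le C\|\delta\|_{L^2}^2$. For $x=(e^1-\xi^1)-(e^2-\xi^2)$, adjoin $\xi^x$ to both fields at once. Then (2.12) gives
$$\|x\|_{L^2}^2=\mathbb E\langle\delta,\xi^x\rangle\le C\|\delta\|_{L^2}\|x\|_{L^2}.$$

*Step 3: stability and existence.* We have $\langle D\delta,G\delta\rangle=0$, and $\mathbb E\langle D\delta,e^1-e^2\rangle=0$ by (2.13). Insert (2.10) into (2.9). When $\psi^1$ and $\psi^2$ differ by a differentiable function, this yields

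$$
\mu\|\delta\|_{L^2}\le|s_1-s_2|\,\|Gz^2\|_{L^2}+|t_1-t_2|\,\|e^2\|_{L^2}+\sup|\nabla(\psi^1-\psi^2)|. \tag{2.15}
$$

Together with (2.14), this proves uniqueness in law. Comparison with the $(0,0)$-solution shows that every solution has $\|z\|_{L^2}\le B$.

Until Step 6, assume that $a$ and $b$ are $C^2$ with bounded Hessians. The bounds $B$ will not depend on the size of these Hessians. The derivative of $z$ with respect to $h$ is the symmetric matrix

$$
J=-\big(\nabla^2\psi(z)+sG+t^2\mathcal S(\chi)\big)^{-1}.
$$

Strong monotonicity gives $\|J\|\le1/\mu$, $J_{ww}\preceq0$ and $J_{uu}\succeq0$. By the symmetry in Step 1, $\mathbb EJ$ is block diagonal. Thus
$$\mathcal T(Q,\chi)=(\mathbb Ezz',\mathbb EJ)$$
is a continuous self-map of the closed convex cone of pairs allowed in Definition 2.2. By Stein's lemma, its fixed points are $(s,t)$-solutions.

Suppose $(Q,\chi)=\alpha\mathcal T(Q,\chi)$ with $0<\alpha\le1$. Then $(Q,\chi)/\alpha$ gives an $(s,t\sqrt\alpha)$-solution, so all such pairs lie in a bounded set. Brouwer's theorem, applied to $\mathcal T$ followed by radial projection onto a large ball, now gives a fixed point of $\mathcal T$. We use this solution below. It has $\chi=\mathbb EJ$, and by (2.11) the moments of $z$ of each fixed order are bounded by $B$.

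*Step 4: the value is nearly constant along the path.* Define

$$
\mathcal V(s,t,\psi)=\mathbb E\Big[\psi(z)+h'z+\frac s2z'Gz+\frac t2z'e\Big].
$$

For two coupled solutions, (2.10) and (2.13) give

$$
\mathcal V_2-\mathcal V_1=\frac{s_2-s_1}2\,\mathbb Ez^{2\prime}Gz^2+\frac{t_2-t_1}2\,\mathbb Ez^{2\prime}e^2+\mathbb E(\psi^2-\psi^1)(z^2)+\mathrm{Rem}, \tag{2.16}
$$

where

$$
\mathrm{Rem}=\mathbb E\big[\psi^1(z^2)-\psi^1(z^1)+\langle q^1,\delta\rangle\big]+\frac{s_1}2\mathbb E\delta'G\delta+\frac{t_1}2\mathbb E\langle\delta,e^1-e^2\rangle .
$$

The first and third terms are $O(\|\delta\|_{L^2}^2)$. By Hölder's inequality, the second is at most $\|\delta\|_{L^2}^{3/2}(\mathbb E\|G\|^4|\delta|^2)^{1/4}$ in absolute value. In view of (2.15), the remainder is of smaller order than the change in parameters. Hence $\mathcal V$ is differentiable, and its derivatives can be read from (2.16).

Write $G=\sum_kg_kA_k$ with independent standard normal $g_k$, and let $L_x$ be the matrix with columns $A_kx$. Then $L_xL_x'=\mathcal S_0(xx')$ and $\partial z/\partial g_k=sJA_kz$. Gaussian integration by parts gives

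$$
\mathbb Ez'Gz=2s\,\mathbb E\operatorname{tr}\big(J\mathcal S_0(zz')\big),\qquad 
\mathbb Ez'e=2t\,\mathbb E\operatorname{tr}\big(J\mathcal S(Q)\big).
$$

Along $(s,t)=(\sin\vartheta,\cos\vartheta)$, therefore,

$$
\Big|\frac{d\mathcal V}{d\vartheta}\Big|\le\frac1\mu\Big(\mathbb E\|\mathcal S_0(zz')-\mathcal S_0(Q)\|_*+\|(\mathcal S_0-\mathcal S)(Q)\|_*\Big). \tag{2.17}
$$

Let $\nabla z$ be the Jacobian of $z$ with respect to all the standard normal variables that generate $(G,h,\xi)$. By (2.8),

$$
\nabla z\nabla z'=J\big(s^2\mathcal S_0(zz')+\operatorname{Cov}h+t^2\mathcal S(Q)\big)J\preceq\frac{B(1+|z|^2)}nI .
$$

The Gaussian Poincaré inequality gives $\operatorname{Cov}z\preceq(B/n)I$. Since $\mathbb Eu=0$, we obtain $Q_u\preceq(B/n)I$. The last norm in (2.17) is therefore at most $B\Delta$.

For the first norm, observe that $\sum_jL_{\mathbf e_j}'L_{\mathbf e_j}$, summed over the coordinate vectors, is the Gram matrix $(\operatorname{tr}A_kA_l)_{k,l}$. Its norm equals that of $\operatorname{Cov}(\operatorname{vec}G)$. The linear map $x\mapsto L_xL_z'$ thus has squared Hilbert–Schmidt norm

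$$
\sum_j\|L_{\mathbf e_j}L_z'\|_F^2\le v^2\|L_z\|_F^2\le C|z|^2/n .
$$

Apply the Poincaré inequality to each entry of $L_zL_z'$ and sum:

$$
\mathbb E\|\mathcal S_0(zz')-\mathcal S_0(Q)\|_F^2\le\frac Cn\,\mathbb E\big[|z|^2\|\nabla z\|^2\big]\le\frac B{n^2}.
$$

The matrices have dimension at most $Cn$, so the expected trace norm is at most $Bn^{-1/2}$. Integrating (2.17),

$$
|\mathcal V(1,0,\psi)-\mathcal V(0,1,\psi)|\le Br_n. \tag{2.18}
$$

*Step 5: from values to distributions.* We may assume $r_n\le1$, since otherwise the moment bounds suffice. Let $\phi$ be a smooth 1-Lipschitz function of $w$ with $\|\nabla^2\phi\|\le r_n^{-1/2}$. For $0\le\nu\le\nu_0:=\mu r_n^{1/2}/2$, the function $a+\nu\phi$ is $\mu/2$-strongly convex, and its minimizer has norm at most $K+1$. So (2.18) applies to it.

By (2.16), the derivative of $\nu\mapsto\mathcal V(s,t,\psi+\nu\phi)$ is $\mathbb E\phi(w)$, evaluated at the perturbed solution. By (2.15), this differs from its value at $\nu=0$ by at most $2\nu/\mu$. Integrating over $[0,\nu_0]$ at both ends of the path gives

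$$
|\mathbb E\phi(\hat w)-\mathbb E\phi(w^\circ)|\le B(r_n/\nu_0+\nu_0)\le Br_n^{1/2}.
$$

Every 1-Lipschitz function is uniformly within $Cr_n^{1/2}$ of such a $\phi$. This follows from the dimension-free regularization of Lasry and Lions (1986) and a further mollification. Kantorovich duality gives $W_1(\hat w,w^\circ)\le Br_n^{1/2}$.

*Step 6: removing smoothness.* For $0<\tau\le1$, replace $a$ and $b$ by their Moreau envelopes with parameter $\tau$. Convolve these with a Gaussian kernel so narrow that the gradient changes by at most $\mu\tau$. Call the result $\psi_\tau=a_\tau-b_\tau$. It is smooth, $b_\tau$ is even, and both Hessians lie between $(\mu/2)I$ and $\tau^{-1}I$. Moreover, for $q=\nabla\psi_\tau(z)$ there is a pair $(\bar z,\bar q)$ with

$$
\bar q\in\partial\psi(\bar z),\qquad|\bar q-q|\le\tau,\qquad|\bar z-z|=\tau|\bar q|. \tag{2.19}
$$

The parameters $(Q_\tau,\chi_\tau)$ of the $(0,1)$-solutions for $\psi_\tau$ are bounded. Let them converge to $(Q,\chi)$ along a sequence $\tau\to0$, and generate all fields from one standard normal vector. By (2.19), $\bar z_\tau$ solves (2.10) for $\psi$ and $(Q,\chi)$, with the field perturbed by a term that tends to zero in $L^2$. So $z_\tau$ converges in $L^2$, and (2.3) passes to the limit. If $b(u)=|u|^2/2$, the identity $\chi_u=\mathbb EJ_{uu}$ becomes $\chi_u=(I+T)^{-1}$ in the limit.

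Finally, fix $(s,t)=(1,0)$ or $(0,1)$, and couple the solutions $z^1$ for $\psi$ and $z^2$ for $\psi_\tau$. By (2.13), $\mathbb E\langle D\delta,q^1-q^2\rangle=0$. Replacing $(z^2,q^2)$ by $(\bar z^2,\bar q^2)$ changes this expectation by at most $B\tau$. Hence (2.9) gives $\|\delta\|_{L^2}\le B\sqrt\tau$. By (2.14) and the tail bound for $\|G\|$, also $\mathbb E|q^1-q^2|\le B\sqrt\tau$.

Letting $\tau\to0$ proves the first bound of the theorem. Since $\nabla a_\tau$ is $\tau^{-1}$-Lipschitz, the second distance is at most $B(\sqrt\tau+r_n^{1/2}/\tau)$. Take $\tau=r_n^{1/3}$. ∎

**Proof of Theorem 2.7.** Define $Z$ by (2.2). Let the rows of $\sqrt n\tilde Z$ have the periodic autocovariance
$$\sum_{j\in\mathbb Z}\Gamma_Y(\ell+jn)=\operatorname{av}[F(\theta)e^{i\ell\theta}].$$
Since $\|F(\theta)\|\le K$, both matrices satisfy Assumption 2.1. Here and below, $K$ is enlarged when necessary.

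Their covariances differ by $n^{-1}\sum_\ell E_\ell\otimes\Gamma_Y(\ell)$, where
$$(E_\ell)_{st}=\mathbf 1\{t-s\equiv\ell \bmod n\}-\mathbf 1\{t-s=\ell\}.$$
This is a partial permutation matrix with $\|E_\ell\|_*=\min(|\ell|,n)\le\sqrt{n|\ell|}$. The two blocks in the definition of $\Delta$ are, up to transposition, $n^{-1}\sum_\ell\operatorname{tr}(M_w\Gamma_Y(\ell))E_\ell$ and $n^{-1}\sum_\ell\operatorname{tr}(M_uE_\ell)\Gamma_Y(\ell)$. Consequently,

$$
\Delta\le\frac{1+m/n}n\sum_\ell\min(|\ell|,n)\|\Gamma_Y(\ell)\|\le Cn^{-1/2}.
$$

For unit $w$, the matrix $n\operatorname{Cov}(Zw)$ is Toeplitz with symbol $w'Fw$. It dominates $x(I-N)$, where $N\succeq0$ is the Toeplitz matrix of the indicator of $\{w'Fw<x\}$. If $\operatorname{rank}P=\alpha n$, choose $x=(\pi\alpha/K)^K$. Then $\operatorname{tr}N\le\alpha n/2$, so $\mathbb E|PZw|^2\ge x\alpha/2$. This verifies Assumption 2.4.

For symmetric $M$, the matrix $\mathbb E\tilde ZM\tilde Z'$ is circulant with eigenvalues $\operatorname{tr}(MF(\theta))/n$. For a symmetric circulant $N$ with eigenvalues $g(\theta)$, we have $\mathbb E\tilde Z'N\tilde Z=\operatorname{av}[gF]$. Thus $T$, $U$, $\chi_u=(I+T)^{-1}$ and $Q_u=\chi_uU\chi_u$ are all circulant. Denote the eigenvalues of $\chi_u$ and $U$ by $\omega$ and $F^\circ/n$. Then

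$$
R=\operatorname{av}[\omega F],\qquad V=n^{-1}\operatorname{av}[\omega^2F^\circ F].
$$

Both matrices are nonsingular, as shown at the start of the Appendix for any penalty. So $\chi_w=-\mathbb E[\partial w^\circ/\partial\zeta]$. Completing the square in $\beta$ shows that the state equations with $\chi_u=(I+T)^{-1}$ are equivalent to (2.4)–(2.6).

For the lasso, apply Theorem 2.5. For a strongly convex penalty, apply Theorem 2.3 and Markov's inequality. In the latter case $\|\chi_w\|\le K$, so $\omega\ge c$, and again $R\succeq cI$ and $\|V\|\le C/n$.

The last $p$ coordinates of $-\hat q$ are $\mathcal X'(y-\mathcal X\hat\beta)/n$, and those of $-q^\circ$ are $\zeta_X+R_X(\beta^\dagger-\beta^\circ)$. This gives (2.7). Finally, $\beta^\circ$ is a $C$-Lipschitz function of $\zeta_X$, so $|\beta^\circ-\beta^*|$ has variance at most $C/n$. ∎

## 3. Stochastic regression

We first specialize to predictors and errors that are independent of each other.

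**Proposition 3.1.** *Let $\{X^t\}$ and $\{\varepsilon^t\}$ be independent centered stationary Gaussian processes, each satisfying Assumption 2.6(a), with $F_X\succeq K^{-1}I$ and $F_\varepsilon\ge K^{-1}$. Let $p$, $n$, $\beta^*$ and the penalty be as in Theorem 2.7. Then its conclusions hold with*

$$
\beta^\dagger=\beta^*,\qquad F^\circ(\theta)=F_\varepsilon(\theta)+\mathbb E\big[(\beta^\circ-\beta^*)'F_X(\theta)(\beta^\circ-\beta^*)\big].
$$

**Proof.** Here $F=\operatorname{diag}(F_\varepsilon,F_X)\succeq K^{-1}I$. So Assumption 2.6(b) holds with a larger $K$, and $F_{X\varepsilon}=0$. ∎

**Remarks.**

(a) For the lasso with $p\ge n/K$, the predicted error is of order one, so the proposition determines $|\hat\beta-\beta^*|$ up to a factor $1+o(1)$. Indeed, each coordinate of $R_X(\beta^\circ-\beta^*)$ is within $\lambda/\sqrt n$ of a Gaussian variable whose variance is at least $c/n$.

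(b) For the lasso, (A.3) below gives $\omega=1+O(\kappa)$. When the selected model is small relative to $n$, we therefore have $R_X\approx\Gamma_X(0)$ and $nV_X\approx\operatorname{av}[F^\circ F_X]$. Dependence then acts through an integrated spectrum, as Basu and Michailidis expected. If the errors are white noise and the estimation error is small, $F^\circ$ is nearly flat, and the temporal dependence of the predictors drops out to first order. This is consistent with the merging error curves in their simulations.

(c) Suppose the predictors are independent series with common spectrum $g$, so that $F_X=gI$. Then $\beta_j^\circ$ is a $N(\beta_j^*,\sigma^2/n)$ variable soft-thresholded at $\lambda/(r\sqrt n)$, where

$$
\omega=\frac1{1+\kappa g/r},\qquad r=\operatorname{av}[\omega g],\qquad 
\sigma^2=\frac{\operatorname{av}\big[\omega^2g\,(F_\varepsilon+g\,\mathbb E|\beta^\circ-\beta^*|^2)\big]}{r^2}.
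$$

Since $\omega g\le r/\kappa$, fitting many coefficients flattens the spectral peaks.

**Comparison with existing results.** The bounds of Basu and Michailidis (2015), and later bounds under mixing conditions such as those of Wong, Li and Tewari (2020), control the order of the error from above. Proposition 3.1 gives its value and the law of the estimate. When $F_X$ and $F_\varepsilon$ are constant, $\omega=1-\kappa$, and the equations reduce to those of Celentano, Montanari and Wei (2023).

The exact results for dependent samples that we know of require special structure. Atanasov, Zavatone-Veth and Pehlevan (2024) treat ridge regression with a Kronecker covariance. Tieplova, Lahiry and Barbier (2025) study Bayesian estimation with autoregressive predictors. Akhtiamov et al. (2024) extend the min–max theorem to independent blocks, and Mallory, Huang and Austern (2025) extend it to finite sums of Kronecker products of positive semidefinite matrices.

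Remark (c) has such a structure. In general, however, a covariance of that form forces $\Gamma(\ell)=\Gamma(\ell)'$ at every lag, which rules out one series leading another. Theorem 2.3 has no such restriction. In the quadratic case, its equation for $\chi$ is the matrix Dyson equation for correlated random matrices [Ajanki, Erdős and Krüger (2019)].

## 4. Transition matrix estimation in VAR models

Consider a stable $p$-dimensional model

$$
X^t=A_1X^{t-1}+\dots+A_dX^{t-d}+\varepsilon^t,\qquad \varepsilon^t\overset{\text{i.i.d.}}\sim N(0,\Sigma_\varepsilon),
$$

and put $\mathcal A(z)=I-\sum_\ell A_\ell z^\ell$. The $\ell_1$-penalized least squares problem separates into $p$ regressions. In the $i$th, the response is $X_i^t$, the predictors are $(X^{t-1},\dots,X^{t-d})$, and $\beta^*$ is the $i$th row of $[A_1:\dots:A_d]$.

**Proposition 4.1.** *Let $d\le K$ and $p\le Kn$. Suppose the eigenvalues of $\Sigma_\varepsilon$, and the singular values of $\mathcal A(z)$ for $|z|=1$, lie in $[K^{-1},K]$. Then, for every $i$, Theorem 2.7 applies to the $i$th regression, with $Y^t=(\varepsilon_i^t,X^{t-1},\dots,X^{t-d})$.*

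**Proof.** Up to sign, the $A_\ell$ are Fourier coefficients of $\mathcal A$. So $\|A_\ell\|\le K$ and $|\beta^*|\le C$. It follows that $\|\mathcal A(z)^{-1}\|\le2K$ on an annulus $\big||z|-1\big|\le c$. Hence $F_Y$ has a bounded analytic extension to a strip, and $\|\Gamma_Y(\ell)\|\le Ce^{-c|\ell|}$. This is Assumption 2.6(a).

For a unit vector $w=(w_0,w_1,\dots,w_d)$, write $w'Y^t=\sum_{\ell=0}^dv_\ell'X^{t-\ell}$, with $v_0=w_0\mathbf e_i$ and $v_\ell=w_\ell-w_0A_\ell'\mathbf e_i$. Then $\sum_\ell|v_\ell|^2\ge c$. The spectral density of $\{X^t\}$ is bounded below, so

$$
w'F_Y(\theta)w\ge c\,\Big|\sum_{\ell=0}^dv_\ell e^{i\ell\theta}\Big|^2 .
$$

The right side is a nonnegative trigonometric polynomial with mean at least $c$. By the Fejér–Riesz theorem, it equals $\gamma\prod_j|e^{i\theta}-z_j|^2$, with at most $d$ roots, all in the closed unit disk. Each factor is at most 4, so $\gamma\ge c4^{-d}$. The set where the polynomial is below $x$ thus has measure at most $Cx^{1/(2d)}$. This is Assumption 2.6(b). ∎

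Although $\varepsilon_i^t$ is uncorrelated with the current predictors, $\operatorname{av}[\omega F_{X\varepsilon}]$ need not vanish when $\omega$ is nonconstant. The resulting bias appears in the simplest model.

**Example 4.2.** Let $d=1$, $A_1=\rho I$ with $0<\rho<1$ fixed, $\Sigma_\varepsilon=I$ and $n/K\le p\le Kn$, and use the lasso. The predictors have spectrum $gI$, with $g(\theta)=(1+\rho^2-2\rho\cos\theta)^{-1}$. As in Remark (c), $R_X=rI$ and

$$
\omega g=\frac1{1+\rho^2+\kappa/r-2\rho\cos\theta}=\frac{\rho^\dagger/\rho}{1+\rho^{\dagger2}-2\rho^\dagger\cos\theta}.
$$

The second equality defines $\rho^\dagger\in(0,\rho)$, and it gives $\kappa/r=(\rho-\rho^\dagger)(1-\rho\rho^\dagger)/\rho^\dagger$.

Since $\varepsilon_i^t=X_i^t-\rho X_i^{t-1}$, equation (2.4) gives $\beta_j^\dagger=0$ for $j\ne i$, and $\beta_i^\dagger=\operatorname{av}[\omega g\cos\theta]/\operatorname{av}[\omega g]$. Replacing the averages by integrals costs $O(1/n)$. To this accuracy, $\beta_i^\dagger=\rho^\dagger$ and $r=\rho^\dagger/\{\rho(1-\rho^{\dagger2})\}$. Thus, with probability at least $1-Cn^{-c}$,

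$$
(\hat A_1)_{ii}=\rho^\dagger+O(n^{-c}),\qquad\text{where}\qquad 
\frac{(\rho-\rho^\dagger)(1-\rho\rho^\dagger)}{\rho\,(1-\rho^{\dagger2})}=\kappa+O(1/n).
$$

Each null coordinate of $\beta^\circ$ is nonzero with probability at least $c$, so $\kappa\ge c$. The penalty shrinks the diagonal entry by only $O(n^{-1/2})$, yet its estimate is off by a constant. For $\rho=0.5$ and $\kappa=0.25$, we get $\rho^\dagger\approx0.37$. By (2.7), the usual one-step correction does not remove this bias.

**Comparison with existing results.** Basu and Michailidis (2015), Kock and Callot (2015) and Melnyk and Banerjee (2016) give upper bounds for penalized VAR estimates. Deshpande, Javanmard and Mehrabi (2019) recognized that feedback interferes with debiasing, and designed an online correction for very sparse models. For least squares in fixed dimension, the model of Example 4.2 has first-order bias $-(p+1)\rho/n$ [Nicholls and Pope (1988)]. Our formula agrees with this, since $\rho^\dagger\approx\rho(1-\kappa)$ for small $\kappa$, with the number of selected variables in place of $p$. To our knowledge, Proposition 4.1 is the first exact description of the lasso in a VAR model whose dimension is proportional to the sample size.

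## 5. Extension to other regularized estimation problems

With $h=0$, problem (2.1) minimizes $b^*(Zw)+a(w)$, where $b^*$ is the convex conjugate of $b$. Theorem 2.3 therefore covers every even convex loss with a Lipschitz gradient, including the Huber loss and generalized least squares with bounded weights. The penalty need not be separable. Ridge and the elastic net are covered directly. The group lasso, SLOPE and nuclear norm penalties are covered once a ridge term is added.

Stationarity is not used in Theorems 2.3 and 2.5. With $\tilde Z=Z$, they also apply to Gaussian random fields, panels and time-varying models.

## 6. Discussion

For Gaussian time series in proportional dimension, equations (2.4)–(2.6) settle how dependence affects the regularized estimates considered here. The peak of the spectral density controls the quality of the approximation. The error itself depends on the whole spectrum, through $\omega$ and $F^\circ$.

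The theory assumes Gaussian data and $p=O(n)$. It does not cover exponentially many predictors, as the upper bounds of Basu and Michailidis do. It also omits their likelihood-based VAR estimate, whose equations are coupled and whose design repeats the same entries $p$ times, violating Assumption 2.1. We have not optimized the exponents in the approximation errors.

## Appendix: Proof of Theorem 2.5

Add $\mu|\beta|^2/2$ to the penalty, with $0\le\mu\le1$. Consider any solution of the state equations with $\chi_u=\Omega:=(I+T)^{-1}$. In Steps 1–4 we drop the superscript $\circ$. Thus

$$
u=\Omega\eta=\eta-Tu,\qquad Q_u=\Omega U\Omega,\qquad q=-(\zeta+Rw).
$$

Put $\Sigma_x=\operatorname{Cov}(\tilde Zx)$. Fix $\alpha>0$. Assumption 2.4 and the bound on $\Delta$ give $c_\alpha>0$ such that, for large $n$,

$$
\operatorname{tr}(P\Sigma_x)\ge c_\alpha|x|^2\qquad\text{whenever }\operatorname{rank}P\ge\alpha n. \tag{A.1}
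$$

We use finitely many values of $\alpha$, all determined by $K$. For unit $x$, (A.1) implies that $\Sigma_x$ has fewer than $\alpha n$ eigenvalues below $c_\alpha/n$. The same holds for $U=\mathbb E\Sigma_w$, because $w_0=1$.

In particular, $U$ and $\Sigma_x$ have rank above $n/2$. Hence $x'Rx=\operatorname{tr}(\Omega\Sigma_x)$ and $x'Vx=\operatorname{tr}(\Omega U\Omega\Sigma_x)$ are positive. So $R$ and $V$ are nonsingular, whatever the penalty.

*Step 1: the error is bounded.* Identity (2.12) does not require strong convexity. With $x=z$, it gives $\mathbb E\langle w,\zeta+Rw\rangle=\mathbb E|u|^2$. Let $w^0=(1,\beta^*)$, so that $a(w^0)=0$. By convexity, and by (2.12) with $x=(w^0,0)$,

$$
\mathbb Ea(w)+\mathbb E|u|^2\le\mathbb E\langle w^0,Rw\rangle\le C\|u\|_{L^2}.
$$

Hence $\|u\|_{L^2}\le C$ and $\mathbb E\|w\|_1\le C\sqrt n$.

Next apply (2.12) with $x=(0,\eta)$. It gives $\mathbb E\langle\eta,Tu\rangle=-\mathbb E\langle w,\xi_w^x\rangle$, where the coordinates of $\xi^x_w$ are Gaussian with variance at most $C\|\eta\|_{L^2}^2/n$. Truncating them at $L$ standard deviations, we obtain

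$$
\|\eta\|_{L^2}^2=\mathbb E\langle\eta,u\rangle+\mathbb E\langle\eta,Tu\rangle\le C\|\eta\|_{L^2}\big(1+L+e^{-L^2/4}\|w\|_{L^2}\big).
$$

On the other hand, $\|\eta\|_{L^2}^2=\operatorname{tr}U\ge c\|w\|_{L^2}^2$ by (A.1). Choosing $L$ to be a large constant gives $\|w\|_{L^2}\le C$. By (2.8), $\|U\|+\|V\|\le C/n$.

*Step 2: the active set.* Write $\lambda_n=\lambda/\sqrt n$. On the event $\beta_j=0$, the vector $w$ equals the minimizer under the constraint $\beta_j=0$, which does not depend on $\zeta_j$. On this event, $-q_j$ is $\zeta_j$ plus a function of the other coordinates of $\zeta$. The conditional variance of $\zeta_j$ is at least $\lambda_{\min}(V)$, so

$$
\mathbb P\big(\beta_j=0,\ |q_j|\ge(1-\gamma)\lambda_n\big)\le\frac{\gamma\lambda_n}{\sqrt{\lambda_{\min}(V)}},\qquad 0\le\gamma\le1. \tag{A.2}
$$

The case $\gamma=0$ shows that the support $S$ of $\beta$ is almost surely locally constant in $\zeta$. By Stein's lemma,

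$$
\chi_w=\mathbb E(R_{SS}+\mu I)^{-1}, \tag{A.3}
$$

where the matrix is padded with zeros. Put $\alpha_0=\operatorname{tr}\Omega/n$. By (2.8),

$$
n(1-\alpha_0)=\operatorname{tr}(T\Omega)=\operatorname{tr}(\chi_wR)\le\mathbb E|S|, \tag{A.4}
$$

with equality if $\mu=0$.

Suppose $\alpha_0\le1/2$. Then $\mathbb E|S|\ge n/2$, and $|q_j|\ge\lambda_n$ on $S$. Also $\|R\|\le C\alpha_0$ and $\operatorname{tr}V\le C\operatorname{tr}(\Omega U\Omega)\le C\alpha_0$. Therefore

$$
\lambda^2/2\le\mathbb E|\zeta+Rw|^2\le C\alpha_0 .
$$

In all cases, $\alpha_0\ge c_0$ for a constant $c_0>0$.

*Step 3: curvature and existence.* Since $0\preceq\Omega\preceq I$, at least $c_0n/2$ eigenvalues of $\Omega$ are at least $c_0/2$. By (A.1), $R\succeq cI$.

The matrix $U$ has fewer than $c_0n/4$ eigenvalues below $c/n$. Intersect the span of its other eigenvectors with the span of the eigenvectors of $\Omega$ just described, and take the preimage under $\Omega$. This subspace has dimension at least $c_0n/4$, and $x'\Omega U\Omega x\ge c|x|^2/n$ on it. So $Q_u$ has at least $c_0n/4$ eigenvalues of size at least $c/n$. By (A.1) again, $V\succeq(c/n)I$.

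For $\mu>0$, a solution exists by Theorem 2.3. The bounds above are uniform in $\mu$, and $\|\chi_w\|\le C$ by (A.3). A subsequential limit as $\mu\to0$ is a solution for $\mu=0$.

From now on, $\mu=0$ and the solution is arbitrary. We have proved the stated bounds on $R$ and $V$, and (A.4) gives the formula for $\operatorname{tr}\chi_u$.

*Step 4: few coordinates are nearly active.* By (A.2) and (A.4), there is a constant $\gamma>0$ such that the expected number of $j\ge1$ with $|q_j|\ge(1-2\gamma)\lambda_n$ is at most $(1-3c_0/4)n$.

Let $\varphi$ be zero below $1-2\gamma$, one above $1-\gamma$, and linear in between. Put
$$\Phi(q)=\frac1n\sum_{j\ge1}\varphi(|q_j|/\lambda_n).$$
This function is $C$-Lipschitz, and $q$ is $C$-Lipschitz in $\zeta$. Hence

$$
\mathbb E\Phi(q)\le1-3c_0/4,\qquad\operatorname{Var}\Phi(q)\le C/n,\qquad \operatorname{Var}|w|\le C/n. \tag{A.5}
$$

*Step 5: a strongly convex problem with the same limit.* For $0<\nu<1/2$, consider (2.1) with $Z,\tilde Z$ replaced by $\sqrt{1-\nu}\,Z,\sqrt{1-\nu}\,\tilde Z$, and with

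$$
a_\nu(w)=a(w)+\tfrac\nu2w'Rw,\qquad b_\nu(u)=\tfrac12|u|^2+\tfrac\nu2u'Tu,\qquad h\sim N(0,\nu\mathcal S(Q)).
$$

The same pair $(Q,\chi)$ solves its state equations. Indeed, the total field $h+\xi$ has covariance $\mathcal S(Q)$, the total added quadratic form is $\mathcal S(\chi)$, and $\mathbb E[\xi\mid h+\xi]=(1-\nu)(h+\xi)$.

Let $(w^\nu,u^\nu)$ be the saddle point of this problem. Its optimality conditions are

$$
\begin{aligned}
u^\nu&=(I+\nu T)^{-1}\big(\sqrt{1-\nu}\,Zw^\nu+h_u\big),\\
q^\nu&:=-\big(\sqrt{1-\nu}\,Z'u^\nu+\nu Rw^\nu+h_w\big)\in\partial a(w^\nu).
\end{aligned}
$$

Since $a_\nu$ is $c\nu$-strongly convex and has a minimizer of bounded norm, Theorem 2.3 gives a coupling with

$$
\mathbb E\big[|w^\nu-w^\circ|+|q^\nu-q^\circ|\big]\le C\nu^{-C}n^{-1/12}.
$$

The pair $(w^\circ,q^\circ)$ determines $\zeta$, so this couples $Z$ with $\zeta$. Choose $\nu=n^{-c}$ with $c$ so small that the right side is at most $\nu^2$ for $n\ge C$. By Markov's inequality, (A.5) and Gaussian tail bounds, the following hold with probability at least $1-C\nu$:

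- $|w^\nu-w^\circ|+|q^\nu-q^\circ|\le\nu$;
- $|w^\nu|\le C$, $\|Z\|\le C$ and $|h|\le C\sqrt\nu$;
- the set $\mathcal N=\{j\ge1:|q_j^\nu|\ge(1-\gamma)\lambda_n\}$ has at most $(1-c_0/2)n$ elements.

On this event, the optimality conditions give

$$
|q^\nu+Z'Zw^\nu|\le C\sqrt\nu. \tag{A.6}
$$

*Step 6: return to the lasso.* This step follows the nearly active set argument of Bayati and Montanari (2012). We first show that, with probability at least $1-Ce^{-cn}$,

$$
|Zx|\ge c|x|\qquad\text{for all }x\text{ with }\|x\|_0\le(1-c_0/4)n. \tag{A.7}
$$

For unit $x$, Assumption 2.4 shows that $\operatorname{Cov}(Zx)$ has at least $(1-c_0/8)n$ eigenvalues of size at least $c/n$. So
$$\mathbb P(|Zx|\le t)\le(Ct)^{(1-c_0/8)n}$$
for small $t$. The unit vectors in (A.7) have a $ct$-net of size at most $2^m(C/t)^{(1-c_0/4)n}$. The union bound over this net is at most $C^nt^{c_0n/8}$, which is below $e^{-n}$ for a small constant $t$. Together with $\|Z\|\le C$, this proves (A.7).

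Let $\hat w$ be any lasso solution, and put $x=\hat w-w^\nu$. Comparing objective values,

$$
\tfrac12|Zx|^2+\big[a(\hat w)-a(w^\nu)-\langle q^\nu,x\rangle\big]\le-\langle q^\nu+Z'Zw^\nu,x\rangle.
$$

The bracket equals $\sum_{j\ge1}(\lambda_n|\hat\beta_j|+q_j^\nu\hat\beta_j)$. Every term is nonnegative, and $\beta^\nu$ vanishes outside $\mathcal N$. By (A.6),

$$
\tfrac12|Zx|^2+\gamma\lambda_n\|x_{\mathcal N^c}\|_1\le C\sqrt\nu\,|x|.
$$

Let $x^{(1)}$ keep the coordinates of $x$ in $\mathcal N$ and the $\lfloor c_0n/4\rfloor$ largest of the others. Put $x^{(2)}=x-x^{(1)}$. Then
$$|x^{(2)}|\le C\|x_{\mathcal N^c}\|_1/\sqrt n\le C\sqrt\nu\,|x|.$$
Applying (A.7) to $x^{(1)}$ gives

$$
c|x|\le|Zx|+C|x^{(2)}|\le C\nu^{1/4}|x|^{1/2}+C\sqrt\nu\,|x|.
$$

Thus $|x|\le C\sqrt\nu$ for $n\ge C$. Since $\hat q=-Z'Z\hat w$, (A.6) also gives $|\hat q-q^\nu|\le C\sqrt\nu$. With the coupling of Step 5, this proves the theorem. ∎

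## References

Ajanki, O. H., Erdős, L. and Krüger, T. (2019). Stability of the matrix Dyson equation and random matrices with correlations. *Probab. Theory Related Fields* **173**.

Akhtiamov, D., Bosch, D., Ghane, R., Varma, K. N. and Hassibi, B. (2024). A novel Gaussian min-max theorem and its applications. Preprint.

Atanasov, A., Zavatone-Veth, J. A. and Pehlevan, C. (2024). Risk and cross validation in ridge regression with correlated samples. Preprint.

Bandeira, A. S., Boedihardjo, M. T. and van Handel, R. (2023). Matrix concentration inequalities and free probability. *Invent. Math.* **234**.

Barbier, J. and Macris, N. (2019). The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Related Fields* **174**.

Basu, S. and Michailidis, G. (2015). Regularized estimation in sparse high-dimensional time series models. *Ann. Statist.* **43** 1535–1567.

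Bayati, M. and Montanari, A. (2012). The LASSO risk for Gaussian matrices. *IEEE Trans. Inform. Theory* **58**.

Bellec, P. C. and Koriyama, T. (2023). Existence of solutions to the nonlinear equations characterizing the precise error of M-estimators. Preprint.

Celentano, M., Montanari, A. and Wei, Y. (2023). The Lasso with general Gaussian designs with applications to hypothesis testing. *Ann. Statist.* **51**.

Deshpande, Y., Javanmard, A. and Mehrabi, M. (2019). Online debiasing for adaptively collected high-dimensional data with applications to time series analysis. arXiv:1911.01040.

Jones, C. and Pesenti, L. (2024). Fourier analysis of iterative algorithms. Preprint.

Kock, A. B. and Callot, L. (2015). Oracle inequalities for high dimensional vector autoregressions. *J. Econometrics* **186**.

Lasry, J.-M. and Lions, P.-L. (1986). A remark on regularization in Hilbert spaces. *Israel J. Math.* **55**.

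Mallory, M. E., Huang, K. H. and Austern, M. (2025). Universality of high-dimensional logistic regression and a novel CGMT under dependence with applications to data augmentation. *Conference on Learning Theory*.

Melnyk, I. and Banerjee, A. (2016). Estimating structured vector autoregressive model. arXiv:1602.06606.

Miolane, L. and Montanari, A. (2021). The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. *Ann. Statist.* **49**.

Nicholls, D. F. and Pope, A. L. (1988). Bias in the estimation of multivariate autoregressions. *Austral. J. Statist.* **30A**.

Thrampoulidis, C., Oymak, S. and Hassibi, B. (2015). Regularized linear regression: a precise analysis of the estimation error. *Conference on Learning Theory*.

Tieplova, D., Lahiry, S. and Barbier, J. (2025). Information-theoretic limits and approximate message-passing for high-dimensional time series. Preprint.

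Wong, K. C., Li, Z. and Tewari, A. (2020). Lasso guarantees for β-mixing heavy-tailed time series. *Ann. Statist.* **48**.
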